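# Sharper measures in the rational case of the theory of linear forms in logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a commutative algebraic group of dimension $g$ over a number field $k$, let $H$ be a connected subgroup of codimension $t$, and let $u$ be a complex or ultrametric logarithm of a point $p\in G(k)$. If $\log b$ bounds the height of $\operatorname{Lie}H$, we prove, under a non-degeneracy condition on $u$, that
$$\log \mathrm d(u,\operatorname{Lie}H)\ge -c\,(\log b)\max\{1,h(p)\}^{g/t}.$$
Gaudron predicted this inequality and obtained it with $(\log b)^{1+(g+1)/t}$. For abelian varieties we also give a measure that is uniform in the variety. Its constant is $g^{O(g/t)}$, and it involves the degree of $H$ only through its ratio to a power of the height of $p$. The proofs use an interpolation lemma for weighted jets and, for varieties with complex multiplication, the Cartier operator.

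## Notation and conventions

For a place $w$ of a number field $K$, the absolute value $|\cdot|_w$ on $\mathbf C_w$ extends the usual one on $\mathbf Q$, and $n_w=[K_w:\mathbf Q_w]/[K:\mathbf Q]$. We put $\epsilon_w=1$ if $w$ is archimedean and $\epsilon_w=0$ otherwise. The letter $\ell$ denotes a prime, and $r_\ell=\ell^{-1/(\ell-1)}$. Thus $\sum_{\ell\le x}\log(1/r_\ell)=\log x+O(1)$. Heights are absolute and logarithmic, and $t_G$ is the Lie algebra of $G$.

A *polarization* of an abelian variety $A$ is an ample class $L\in \mathrm{NS}(A)\otimes\mathbf Q$. It is *integral* if it comes from a line bundle. Its Néron–Tate height is $\hat h_L$. For an abelian subvariety $C$ we put $\chi(C)=\chi_L(C)=\deg_L(C)/(\dim C)!$, which is the covolume of the period lattice of $C$.

At an archimedean place, $t_A$ carries the norm defined by the Riemann form of $L$. At a place above $\ell$, its unit ball is the Lie algebra of the Néron model over a field of semistable reduction. The exponential then maps the ball $\|z\|<r_\ell$ injectively into the formal group. The stable Faltings height is normalized so that, for any basis $(e_i)$ of $t_A$,
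$$\sum_w n_w\log\|e_1\wedge\dots\wedge e_g\|_w=h_F(A)+\tfrac12\log\chi(A).\tag{1}$$

## 1. Introduction

Let $G$ be a connected commutative algebraic group of dimension $g$ over a number field $k_0$, with a projective embedding and a basis of $t_G$. Let $k\supset k_0$ be a number field of degree $D$ and $v_0$ a place of $k$. Consider a logarithm $u\in t_G(\mathbf C_{v_0})$ of a point $p\in G(k)$. Let $H$ be a connected $k$-subgroup of codimension $t\ge1$, let $V=t_H$, and let $b\ge e$ satisfy $\log b\ge h(V)$. Put $h=\max\{1,h(p)\}$.

Gaudron [G07, Théorème 1.1] proved that
$$\log \mathrm d(u,V)\ge -c(G,k,v_0,\|u\|)\,(\log b)^{1+\frac{g+1}{t}}\,h^{g/t}$$
when no positive multiple of $p$ lies in a proper algebraic subgroup. He expected the term $(g+1)/t$ to be superfluous. We confirm this under a weaker hypothesis, which allows the periodic case:

> **(H)** $u\notin t_{G'}(\mathbf C_{v_0})$ for every connected algebraic subgroup $G'$ with $H\subset G'\ne G$.

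For $t=1$ this only says that $u\notin V$.

**Theorem 1.1.** *Under* (H), *there is $c_1=c_1(G,k,v_0,\|u\|)$ such that*
$$\log \mathrm d(u,V)\ge -c_1(\log b)\,h^{g/t}.\tag{2}$$
*If $v_0$ is archimedean, or if the largest abelian quotient of $G$ is zero or has complex multiplication, then $c_1$ depends on $k$ only through $D$. In the remaining case,* (2) *holds with such a constant after its right-hand side is multiplied by $\min\{\log b,\log(eh)\}^{g/t}$.*

In that remaining case, our constant in (2) itself depends on a basis of a Mordell–Weil group. We have not been able to remove this dependence.

Bounds linear in $\log b$ were known for tori [G07, G14]. At archimedean places they were known for hyperplanes in any group [G05] and for abelian varieties [G06, DH], with additional factors involving $\log h$. Ably and Gaudron [AG] treated powers of a CM elliptic curve, and Ballaÿ [Bal] dealt with the periodic case for algebraic hyperplanes. The recent theorems of Roth type, such as [OAI, Ch], concern a fixed logarithm and are ineffective. They do not address the dependence on $p$.

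### 1.1. General data

Theorem 1.1 will be reduced to abelian varieties, for which we prove more precise statements. Until §5, $G=A$ is an abelian variety with a polarization $L$ defined over $k$. We fix a real number $\mathfrak e\ge e$. If $v_0$ lies above a prime $\ell_0$, we require $\mathfrak e\|u\|<r_{\ell_0}$. Put
$$h_A=\max\{h_F(A),\log(e+D)\},\qquad \mathfrak d=1+\frac{D}{\log\mathfrak e}\log\Big(e+\frac D{\log\mathfrak e}\Big).$$
Abelian subvarieties are taken over $\overline k$.

### 1.2. Results

**Theorem 1.2.** *There is an absolute constant $c_2$ with the following property. Let $\alpha\ge1$ be a rational number such that*
$$\alpha\log\mathfrak e\ge D\hat h_L(p)+\epsilon_{v_0}\mathfrak e^2\|u\|^2$$
*and $\chi(A)\le\alpha^{\operatorname{codim}C}\chi(C)$ for all abelian subvarieties $C$. Put*
$$\mathfrak a=1+\frac D{\log\mathfrak e}\Big(h_A+\log^+\frac{\chi(H)}{\alpha^{g-t}}\Big).$$
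*Suppose that $sp\notin C$ whenever $1\le s\le c_2g^4\mathfrak d$ and $H\subset C\ne A$. Then*
$$\log \mathrm d(u,V)\ge-(c_2g)^{9+7g/t}\,(\mathfrak a\log\mathfrak e)\Big(\frac{\mathfrak d\,(\mathfrak a\alpha)^g}{\chi(A)}\Big)^{1/t}.$$

The second condition on $\alpha$ holds if $L\le L_0$ for an integral polarization $L_0$ with $\chi_{L_0}(A)\le\alpha$. Since $L$ may be fractional, the factors of a product can be given different weights.

The bound has the shape of [G07, Théorèmes 1.2 and 1.3], apart from a term $\log D$ in $\mathfrak a$. The constant no longer depends on $A$ or $v_0$, and $h(V)$ is replaced by a quantity that decreases as the height of the point grows. The following case shows the effect.

**Corollary 1.3.** *Let $E/k$ be an elliptic curve with its principal polarization. Let $u_1,\dots,u_n$ be logarithms of $P_1,\dots,P_n\in E(k)$, with $e\|u_i\|<r_{\ell_0}$ if $v_0\mid\ell_0$. Let $b_1,\dots,b_n$ be integers with gcd $1$ such that $\sum b_iP_i$ is not torsion. Choose rational numbers $V_i\ge\max\{1,D\hat h(P_i)+\epsilon_{v_0}e^2\|u_i\|^2\}$, and put*
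$$\Omega=V_1\cdots V_n,\qquad B'=\Omega^{-1}\sum b_i^2V_i .$$
*Then, with an absolute constant $c_3$,*
$$\log\Big\|\sum b_iu_i\Big\|\ge-(c_3n)^{8n}D^{n+2}\log(eD)\;\Omega\;(h_E+\log^+B')^{n+1}.$$

*Proof.* Apply Theorem 1.2 to $A=E^n$, $L=\sum V_i^{-1}\mathrm{pr}_i^*(0)$, $H=\{\sum b_ix_i=0\}$, $\alpha=n$ and $\mathfrak e=e$. Here $\chi(A)=1/\Omega$, $\chi(H)=B'$ and $\mathrm d(u,V)\le\|\sum b_iu_i\|$. ∎

To our knowledge, the previous explicit measures for one form in $n$ elliptic logarithms have constants of the order of $n^{cn^2}$ (see [Da, G06]), and involve $\log\max|b_i|$ in place of $\log^+B'$. The parameter $B'$ gives an elliptic analogue of Baker's sharpening [Bak]: if $\log\|\sum b_iu_i\|\le-\varepsilon\sum b_i^2V_i$, then $\sum b_i^2V_i\le c(\varepsilon,n,D,h_E)\,\Omega$, with no factor $\log\Omega$.

The last statement is meant for subvarieties of large degree.

**Theorem 1.4.** *Let $A=A_1\times\dots\times A_n$, where $A_i/k_0$ has dimension $g_i$ and an integral polarization $L_i$. Equip $A$ with $L_0=\sum L_i$. Let $\alpha_i\ge1$ satisfy $\alpha_i\log\mathfrak e\ge\hat h_{L_i}(p_i)+\epsilon_{v_0}\mathfrak e^2\|u_i\|^2$, and put $a=\mathfrak e\max\alpha_i$. Put $\sigma=1$ if $A$ has complex multiplication, and $\sigma=\log a/\log\mathfrak e$ otherwise. Under* (H),
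$$\log \mathrm d(u,V)\ge-c_4\log\big(a\,\chi_{L_0}(H)\big)\prod_{i=1}^n(\sigma\alpha_i)^{g_i/t},$$
*where $c_4$ depends only on $D$ and the $(A_i,L_i)$.*

For archimedean $v_0$ and without complex multiplication, this is close to the results of [G05, G06].

## 2. Outline of the proofs of Theorems 1.2 and 1.4

We apply the product formula to an interpolation determinant, following Laurent [Lau] and Bost [Bo96]. As in the method of Philippon and Waldschmidt used in [G07], we single out an extremal subgroup and add a factor $\mathbf G_{\mathrm a}$ carrying binomial polynomials. The use of Raynaud's theorem also comes from [G07].

The main change is that an interpolation lemma replaces the zero estimate. The determinant then contains *all* the jets up to a given weight, which has two consequences. No extrapolation is needed, and this explains the size of the constant. Moreover, a change of local coordinates affects the determinant only through Jacobians. The cost of differentiating along $H$ can therefore be read from (1).

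The interpolation lemma is a weighted version of a theorem of Fischler and Nakamaye [FN]. From [OAI] we borrow the use of weighted jets with a transversal part, and the truncation of logarithms that they permit.

For Theorem 1.4 we add Hirata-Kohno's reduction [HK] and Chudnovsky's change of variables, as in [G05]. The formal logarithm then brings denominators. At a prime $\ell$ they essentially affect only as many directions as the rank of the Cartier operator. (The role of reduction modulo $\ell$ in such estimates goes back to [Bo01], and that of densities of primes to [He].) With complex multiplication this rank averages at most half the dimension, and the resulting loss is cancelled by the archimedean places. Without complex multiplication the cancellation fails, which accounts for the factor $\sigma$.

## 3. Preliminaries

### 3.1. Abelian varieties

Let $A$ be defined over $k_0$ and put $K_1=k_0(A[12])$, so that $[K_1:k_0]\le12^{4g^2}$. We use the following known facts.

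**(A1)** Over $K_1$, all endomorphisms and abelian subvarieties of $A$ are defined [Si], and all subquotients are semistable. Homomorphisms do not increase the ultrametric norms. Above a prime $\ell>[K_1:\mathbf Q]+1$, an inclusion of semistable abelian varieties over $K_1$ extends to a closed immersion of Néron models (Raynaud, [BLR, §7.5, Theorem 4]).

**(A2)** One has $h_F(C)+h_F(A/C)\le h_F(A)$ by [Ré], and $h_F(C)\ge-\frac32\dim C$ (Bost, see the appendix of [GR]). Hence every subquotient of $A$ has height at most $h_F(A)+2g$.

**(A3)** A quotient $\pi:A\to A/C_0$ carries a polarization $L'$ whose Riemann forms are the quotient forms. The class $L-\pi^*L'$ is nef, so $\pi$ increases neither norms nor heights. The interpretation of $\chi$ as a covolume gives $\chi(C/C_0)=\chi(C)/\chi(C_0)$ for $C\supset C_0$, and
$$\chi(C_1+C_2)\,\chi\big((C_1\cap C_2)^0\big)\le\chi(C_1)\chi(C_2).$$

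**(A4)** If $L_0$ is integral, then $\chi_{L_0}(C)$ times the orthogonal projection with kernel $t_C$ is the differential of an endomorphism $\varphi_C$ of $A$ [BL, §5.3].

**(A5)** A rigidified symmetric line bundle $\mathcal M$ of class $mL$ has a canonical metric at each place, and these metrics compute $m\hat h_L$. The isomorphism $[j]^*\mathcal M\simeq\mathcal M^{j^2}$ is an isometry. An isomorphism of $\mathcal M$ with one of its translates multiplies each metric by a constant.

Let $x$ be an algebraic point. At an archimedean place, the pull-back of $\mathcal M$ by $z\mapsto x+\exp z$ has a frame of norm $\exp(-\pi m\|z\|^2/2)$. At an ultrametric place, $\mathcal M$ has an analytic frame of norm $1$ on the translate by $x$ of the formal group. Indeed, on each component of the Néron model the canonical metric is proportional to the model metric.

**Lemma 3.1.** *Let $\theta_0$ be a nonzero section of an ample $\mathcal M$ as in* (A5). *For every $j\ge1$, the space $H^0(A_{\overline{\mathbf Q}},\mathcal M^{j^2})$ has a basis whose elements have, at every place, the same supremum norm as $\theta_0$.*

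*Proof.* The section $[j]^*\theta_0$ has this property. The theta group of $\mathcal M^{j^2}$ acts irreducibly on the sections, and each of its elements is a scalar multiple of an element of finite order. By (A5), the elements of finite order are isometries at every place. The images of $[j]^*\theta_0$ under them span the space. ∎

### 3.2. Choice of a quotient

Suppose that $\chi(C)\ge\chi(A)$ for all $C$, and let $Y>1$ and $\delta\ge1$. For $C$ such that $t(C)=\operatorname{codim}(C+H)$ is positive, put
$$N(C)=\big(\delta\,Y^{\operatorname{codim}C}\chi(C)/\chi(A)\big)^{1/t(C)}\ \ge Y.$$
The values of $\chi$ form a discrete set, so $N(C)$ attains its minimum at some $C_0$. Put $N=\lceil N(C_0)\rceil$ and $A'=A/C_0$. Let $H'$ and $p'$ be the images of $H$ and $p$, and put $V'=t_{H'}$, $g'=\dim A'$ and $t'=t(C_0)$. For $C\subset A'$, let $\iota(C)$ be the dimension of the image of $C$ in $A'/H'$.

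**Lemma 3.2.** *Every abelian subvariety $C\subset A'$ satisfies $\chi(C)\ge Y^{\dim C}N^{-\iota(C)}$. If $C+H'=A'$, this lower bound may be multiplied by $\delta$. Moreover,*
$$\chi(A')\le1,\qquad \chi(A')N^{t'}\le2^g\delta Y^{g'},\qquad\chi(C_0)\le N^g.\tag{3}$$

*Proof.* Let $\widetilde C$ be the preimage of $C$ in $A$. If $C+H'\ne A'$, then
$$\chi(C)=Y^{\dim C}N(\widetilde C)^{t'-\iota(C)}N(C_0)^{-t'},$$
and $N(\widetilde C)\ge N(C_0)$. Otherwise $\iota(C)=t'$, and
$$\chi(C)\ge\chi(A)/\chi(C_0)=\chi(A')=\delta Y^{g'}N(C_0)^{-t'}.$$
These last equalities and $\chi(A)\le\chi(0)=1$ also give (3). ∎

### 3.3. Interpolation lemma

Work over $\overline{\mathbf Q}$. Embed $\mathbb G=\mathbf G_{\mathrm a}\times A'\times\mathbf G_{\mathrm a}^r$ in $\overline{\mathbb G}=\mathbf P^1\times A'\times\mathbf P^r$, and let $\mathcal L=\mathcal O(D_0)\boxtimes L'\boxtimes\mathcal O(D_1)$ be an ample $\mathbf Q$-line bundle. Let $W$ be a subspace of $t_{\mathbb G}$, and choose linear coordinates $(x,y)$ with $W=\{y=0\}$. Through the formal exponential, they are formal coordinates at every point of $\mathbb G$.

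Let $T>T'>0$ be rational. Give each $x_i$ the weight $1/T$ and each $y_i$ the weight $1/T'$. The *index* of a series is the least weight of its monomials. Let $q\in\mathbb G$ have infinite order, and put $\Sigma=\{sq:0\le s<S\}$.

**Lemma 3.3.** *For a connected subgroup $G'$ of dimension $d\ge1$, let $o\le\infty$ be the order of $q$ modulo $G'$, and let $\iota(G')=\dim t_{G'}/(t_{G'}\cap W)$. Suppose that every such $G'$ satisfies*
$$\deg_{\mathcal L}\overline{G'}>(1+dS/o)\,(2dT)^d\,(T'/T)^{\iota(G')}.\tag{4}$$
*Then, for all large and sufficiently divisible $m$, the Taylor coefficients of weight $<m$ of a section of $\mathcal L^m$ can be prescribed arbitrarily at the points of $\Sigma$.*

*Proof.* Let $\Gamma\subset\overline{\mathbb G}$ be an irreducible curve with normalization $\widetilde\Gamma$. For each point $\beta$ of $\widetilde\Gamma$ above $\Sigma$, put
$$\mu_\beta=\min_{i,j}\{T\operatorname{ord}_\beta x_i,\ T'\operatorname{ord}_\beta y_j\}.$$
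We claim that
$$\deg_{\mathcal L}\Gamma\ge2\sum_\beta\mu_\beta.\tag{5}$$

Suppose not. Then $\Gamma$ meets $\Sigma$, and after translating both we may assume that they meet at $0$. Let $G'$ be the subgroup generated by $\Gamma\cap\mathbb G$, and let $d$ be its dimension. The closures of the successive sums of $\Gamma\cap \mathbb G$ grow in dimension until they reach $G'$, so the sum map $\widetilde\Gamma^d\dashrightarrow G'$ is dominant.

There are at most $1+dS/o$ sums of $d$ points of $\Sigma\cap\Gamma$. On $t_{G'}$, take as coordinates $\iota(G')$ of the $y_j$ and $d-\iota(G')$ of the $x_i$. Requiring index at least $2dm$ at one point of $G'$ imposes
$$(1+o(1))\,(2dmT)^d(T'/T)^{\iota(G')}/d!$$
linear conditions. By (4), for large $m$ there is a section $f$ of $\mathcal L^m$ whose restriction to $G'$ is nonzero and has index at least $2dm$ at all these sums.

View $f$ as a polynomial in the additive coordinates, with sections on $A'$ as coefficients. The additive coordinates of a sum are the sums of the coordinates. Hence the pull-back of $f$ is a nonzero regular section $f^*$ of a line bundle on $\widetilde\Gamma^d$ that has degree $m\deg_{\mathcal L}\Gamma$ in each factor. Exponential coordinates also add. So $f^*$ has index at least $2dm$ at each $(\beta_1,\dots,\beta_d)$, when a uniformizer at $\beta_i$ is given the weight $1/\mu_{\beta_i}$.

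On the other hand, the orders of $f^*$ along the divisors $\{\beta\}\times\widetilde\Gamma^{d-1}$ have sum at most $m\deg_{\mathcal L}\Gamma<2m\sum\mu_\beta$. For some $\beta_1$, the order is therefore less than $2m\mu_{\beta_1}$. Take the leading coefficient along this divisor and repeat the argument on $\widetilde\Gamma^{d-1}$. After $d$ steps we have found a monomial of $f^*$ of weight less than $2dm$. This contradiction proves (5).

Choose $m_0$ such that $m_0T$, $m_0T'$ and $m_0\mathcal L$ are integral. Let $I$ be the ideal of functions of index at least $m_0$ on $\Sigma$, let $\pi$ be its blow-up, and let $\mathcal E$ be the exceptional divisor. The degree of $\mathcal E$ on the strict transform of $\Gamma$ is $m_0\sum\mu_\beta$, and $-\mathcal E$ is relatively ample. By (5), $m_0\pi^*\mathcal L-2\mathcal E$ is nef. Since $m_0\pi^*\mathcal L-\varepsilon\mathcal E$ is ample for small $\varepsilon>0$, so is $m_0\pi^*\mathcal L-\mathcal E$.

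Serre's vanishing theorem and [Laz, Lemma 5.4.24] now give $H^1(\overline{\mathbb G},\mathcal L^{jm_0}\otimes I^j)=0$ for large $j$. The elements of $I^j$ have index at least $jm_0$, and the lemma follows. ∎

### 3.4. Denominators of formal logarithms

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_\ell$, and let $\mathcal A$ be a smooth commutative group scheme over $\mathcal O$. Consider a finite family of invariant differentials on $\mathcal A$. In formal coordinates $\mathbf z$ at the origin, write $\sum_{\mathbf n\ne0}c_{\mathbf n}\mathbf z^{\mathbf n}$ for the primitive of any member of the family.

**Lemma 3.4.** (a) *In any coordinates, $c_{\mathbf n}\in\mathcal O$ for $|\mathbf n|<\ell$. For all $\mathbf n$ and all $M\ge1$, one has $|c_{\mathbf n}|\,r_\ell^{|\mathbf n|}\le1$ and $|c_{\mathbf n}|\,\ell^{-|\mathbf n|/M}\le M$.*

(b) *Suppose that $\mathcal O$ is unramified and that $\mathcal A$ is an abelian scheme. Let $\kappa$ be the dimension of the span of the Cartier images of the reduced differentials. Put $\rho_i=r_\ell$ for $i\le\kappa$ and $\rho_i=\ell^{-2/\ell^2}$ for $i>\kappa$. Then, in suitable coordinates, $|c_{\mathbf n}|\prod\rho_i^{n_i}\le1$ for all $\mathbf n$.*

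*Proof.* Each $n_ic_{\mathbf n}$ is integral, so $|c_{\mathbf n}|\le|\gcd(\mathbf n)|_\ell^{-1}\le|\mathbf n|$. This gives (a).

For (b), choose a basis $(\omega_i)$ of the invariant differentials whose first $\kappa$ members reduce to a basis of that span. Take for $z_i$ the primitive of $\omega_i$ truncated to degree less than $\ell$. Then $\omega_i-dz_i$ has coefficients of order at least $\ell-1$. The Cartier image of the reduction of $d\sum c_{\mathbf n}\mathbf z^{\mathbf n}$ is
$$\sum_{i,\mathbf n}\big(\overline{\ell n_ic_{\ell\mathbf n}}\big)^{1/\ell}\,\mathbf z^{\mathbf n}\,dz_i/z_i .$$
Its part with $|\mathbf n|<\ell$ is a constant combination of $dz_1,\dots,dz_\kappa$. As $\mathcal O$ is unramified, the only monomials of degree less than $\ell^2$ that can have a non-integral coefficient are $z_1^\ell,\dots,z_\kappa^\ell$, and (a) applies to them. In degree $j\ge\ell^2$, we use $\rho_i\le\ell^{-2/\ell^2}$ and $j\,\ell^{-2j/\ell^2}\le1$. ∎

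## 4. Proofs of Theorems 1.2 and 1.4

We prove the two theorems together, and call them Case I and Case II respectively.

### 4.1. Choice of parameters

In Case I, take $k_0=k$ and replace $L$ by $L/\alpha$. In Case II, take $L=\sum\lceil c\alpha_i\rceil^{-1}L_i$ with $c=nD\chi_{L_0}(A)$, and put $B=a\chi_{L_0}(H)$. These changes do not increase $\mathrm d(u,V)$. In both cases we now have
$$D\hat h_L(p)+\epsilon_{v_0}\mathfrak e^2\|u\|^2\le\log\mathfrak e,\qquad\chi(C)\ge\chi(A)\quad\text{for all }C.\tag{6}$$

Let $\gamma\ge2000g^2$ be an integer, to be fixed in §4.6. Implied constants do not depend on $\gamma$. They are absolute in Case I, and depend only on $D$ and the $(A_i,L_i)$ in Case II.

Put $\delta=\lceil\gamma^2\mathfrak d\rceil$. To an integer $S\ge\delta$ we attach
$$T=\gamma S,\quad Y=8gT,\quad D_0=\frac{4gYS}{\delta},\quad Z=\frac{S\log\mathfrak e}D,\quad F=\lfloor Z/\gamma\rfloor .$$
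Note that $Z\ge\gamma^2$. Write $N_S(C)$ for the function of §3.2 with these values of $Y$ and $\delta$.

* **Case I.** Put $M=1$ and $S_0=\lceil\gamma^2\mathfrak a\rceil\ge\delta$. Let $S\ge S_0$ be the largest integer such that $S\min_CN_S(C)\le S_0N_{S_0}(0)$.
* **Case II.** Put $M=\lceil\log B/(\sigma\log\mathfrak e)\rceil$ and $S=\lceil\gamma^2\mathfrak d\sigma\rceil$.

Section 3.2 now provides $C_0$, $N$, $A'$ and $H'$. We put $D_1=Y/M$ and $T'=T/(MN)$.

In Case I we have
$$\log\frac{\chi(H')}{Y^{\dim H'}}\le\frac S{S_0}\big(\log^+\chi(H)+2g\big).\tag{7}$$
Indeed, let $C_1=(H\cap C_0)^0$, so that $t(C_1)=t$. The maximality of $S$ gives $(S+1)N_{S+1}(C_1)>S_0N_{S_0}(0)$, and hence $Y^{\dim C_1}/\chi(C_1)\le(2S/S_0)^{2g}$. By (A3), $\chi(H')\le\chi(H)/\chi(C_1)$. Since $\log 2x\le x$, we obtain (7).

In Case II we have $\log N\ll\log(a\gamma)$. By (3) and (A3), $\log\chi_{L_0}(H+C_0)\ll\log(B\gamma)$. Compose $d\varphi_{H+C_0}$ with the members of a fixed basis of $t_A^\vee$ that is integral at all finite places. Among the resulting forms choose a basis $\lambda=(\lambda_1,\dots,\lambda_{t'})$ of the forms on $t_{A'}$ that vanish on $V'$. The $\lambda_i$ are defined over $K_1$ and are pull-backs of integral forms on $A'/H'$. Thus
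$$\|\lambda_i\|_w\le1\quad(w\text{ finite}),\qquad\log^+\|\lambda_i\|_w\ll\log(B\gamma)\quad(w\text{ infinite}).\tag{8}$$

### 4.2. Construction of the determinant

In Case I, put $U=0$ and $W_0=V'$. In Case II, put $U=\mathbf G_{\mathrm a}^{t'}$ and let $W_0\subset t_{A'}\oplus t_U$ be the graph of $\lambda$. In both cases let
$$\mathbb G=\mathbf G_{\mathrm a}\times A'\times U,\quad W=t_{\mathbf G_{\mathrm a}}\oplus W_0,\quad q=(1,p',0),\quad\nu=\dim(A'\times U)\le2g.$$
Write $X_0$ for the coordinate on $\mathbf G_{\mathrm a}$ and $X=(X_1,\dots,X_{t'})$ for those on $U$. Choose algebraic linear coordinates $(x_0,x,y)$ on $t_{\mathbb G}$, with $x_0$ the coordinate of $t_{\mathbf G_{\mathrm a}}$ and $W_0=\{y=0\}$. In Case II, we take for $x$ coordinates on $t_{A'}$, and $y=X-\lambda(x)$.

**Verification of (4).** A connected subgroup has the form $G'=U'\times C$, with $U'\subset\mathbf G_{\mathrm a}\times U$ and $C\subset A'$. Let $j$ be the dimension of the projection of $U'$ to $U$. Then $\iota(G')\ge\max\{j,\iota(C)\}$. Also $d\le3g$, so $2dT<Y$.

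If $U'$ does not contain $\mathbf G_{\mathrm a}\times0$, then $o=\infty$. Lemma 3.2 gives
$$\deg\overline{G'}\ge D_1^j\chi(C)\ge Y^d(MN)^{-\iota(G')},$$
so (4) holds.

If $U'$ contains $\mathbf G_{\mathrm a}\times0$, then
$$\deg\overline{G'}\ge D_0D_1^j\chi(C)\ge\frac{4gS}\delta\,Y^d(MN)^{-\iota(G')}.$$
This proves (4) when $o\ge\delta$. If $C+H'=A'$ or $\chi(C)\ge\delta Y^g$, we gain a further factor $\delta$, and (4) holds for every $o$.

There remains the possibility that $o<\delta$, $C+H'\ne A'$ and $\chi(C)<\delta Y^g$. The preimage $C_2$ of $C+H'$ then satisfies $H\subset C_2\ne A$ and $op\in C_2$. In Case I the hypothesis of the theorem excludes this, because $\gamma$ will be $O(g^2)$.

In Case II we exclude it by considering periods, as in [Bal]. We have $\log\chi_{L_0}(C_2)\ll\log(B\gamma)$. The vector $o\,d\varphi_{C_2}(u)$ is nonzero by (H), and its exponential is zero. So $v_0$ is archimedean and this vector is a nonzero period of $A$. For the norm of $L_0$, it follows that
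$$\mathrm d(u,V)\ge \mathrm d(u,t_{C_2})\gg\big(\delta\chi_{L_0}(C_2)\big)^{-1},$$
which implies Theorem 1.4. We may therefore assume that (4) always holds.

**The determinant.** Fix a rigidified symmetric line bundle on $A'$ of class $m_1L'$, with a section $\theta_0\ne0$. Let $m$ tend to infinity through sufficiently divisible integers such that $m/m_1$ is a square, all other parameters being fixed. The space $H^0(\mathcal L^m)$ has a basis of products
$$f=P(X_0)\,\theta\,X^{\mathbf a},\qquad P=\binom{X_0}{F}^{j}X_0^{i},$$
where $0\le i<F$, $jF+i\le mD_0$, $|\mathbf a|\le mD_1$, and $\theta$ is given by Lemma 3.1. In Case I the factor $X^{\mathbf a}$ is absent.

Let $R$ be the number of pairs formed by a point of $\Sigma$ and a monomial in $(x_0,x,y)$ of weight $<m$. Then
$$R\sim S\,m^{\nu+1}T^{\nu+1-t'}T'^{\,t'}/(\nu+1)!.\tag{9}$$
By Lemma 3.3, we can select $R$ of the sections $f$ whose corresponding Taylor coefficients, in algebraic local frames, have a determinant $\Delta\ne0$. Let $K\supset kK_1$ be a number field over which everything is defined. For each place $w\mid v_0$ of $K$, we use an embedding in $\mathbf C_{v_0}$ that extends the given embedding of $k$.

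**Charts.** A *chart* at a place $w$ is a formal parametrization $\phi_w(x',y')$ of $A'\times U$ at the origin, over $\mathbf C_w$, such that each $\phi_w^*y_i$ has index at least $1/T'$. Here $x'$ and $y'$ carry the weights of $x$ and $y$. Since $T'<T$, the linear part of $\phi_w$ is block triangular. Let $a_w$ and $b_w$ be the determinants of its $x$-block and its $y$-block, and put
$$\eta=-\sum_wn_w\log|a_w|_w,\qquad\eta'=-\sum_wn_w\log|b_w|_w,\qquad\eta^*=\max\{0,\eta,\eta+\eta'\}.$$
We also set $x_0=x_0'$ at infinite places, and $x_0=\operatorname{lcm}(1,\dots,F)\,x_0'$ at finite places.

Let $\Delta_w$ be the determinant of the same sections, computed in the coordinates $(x_0',x',y')$ and in frames of norm $1$ at the points $sq$. Changes of frames and of coordinates preserve the ideal of series of index at least $m$. On the quotient by this ideal they are block triangular for the filtration by ordinary degree. Only the values of the frames and the linear parts of the coordinates therefore affect the determinant.

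Let $m\tau$ be the mean exponent of one $x$-variable among the monomials of weight $<m$, and $m\tau'$ that of one $y$-variable. The chart multiplies the determinant by $a_w^{m\tau R}b_w^{m\tau'R}$. We have $\tau\to T/(\nu+2)$ and $\tau'\to T'/(\nu+2)$, so for large $m$,
$$\tau\eta+\tau'\eta'=(\tau-\tau')\eta+\tau'(\eta+\eta')\le T\eta^*.$$
The product formula for $\Delta$, together with $\log\operatorname{lcm}(1,\dots,F)\le2F$, now gives
$$\frac1{mR}\sum_wn_w\log|\Delta_w|_w\ge-S^2\hat h_L(p)-2TF-T\eta^*.\tag{10}$$

We shall often use the *linear chart of scale $\varpi$*, which is $\phi_w=\exp\circ\psi$ with $\psi$ as follows. Take an orthonormal basis of $t_{A'}$ at $w$ that begins with a basis of $V'$. In Case I, $\psi(x',y')$ is the vector with coordinates $\varpi\cdot(x',y')$. In Case II, $\psi(x',y')=(z,\lambda(z)+y')$, where $z$ has coordinates $\varpi x'$.

### 4.3. Ultrametric estimates

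Let $w$ lie above $\ell$. If $w\mid v_0$, use a linear chart with $|\varpi|=r_\ell$. At the other finite places we proceed as follows.

**Case I.** If $\ell\le[K_1:\mathbf Q]+1$, use again a linear chart with $|\varpi|=r_\ell$. Otherwise, (A1) provides formal coordinates $(x',y')$ on the Néron model of $A'$ in which $H'$ is given by $y'=0$. These form a chart.

**Case II.** Take formal coordinates $\mathbf z$ on the Néron model. Let $Q(\mathbf z)$ be the formal primitive of $\lambda$, truncated to degree less than $MN$. The formulas
$$z_i=\varpi_ix_i',\qquad X=Q(\mathbf z)+y'$$
define a chart with $b_w=1$, since $\phi_w^*y-y'$ has order at least $MN=T/T'$ in $x'$. We take
$$|\varpi_i|=\ell^{-1/M}\ \ (\ell\le M),\qquad|\varpi_i|=r_\ell\ \ (M<\ell<MN),\qquad|\varpi_i|=1\ \ (\ell\ge MN).$$
If $A$ has complex multiplication, we make one change. For those $\ell$ with $M<\ell<MN$ that are unramified in $K_1$ and of good reduction, we use the coordinates and the radii of Lemma 3.4(b).

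Put $\xi_w=\log M$ if $\ell\le M$, and $\xi_w=0$ otherwise. By (8) and Lemma 3.4, the coefficients of each $\phi_w^*X_i$ are at most $e^{\xi_w}$ in absolute value.

The polynomial $\binom{s+x_0}{F}$ has integral coefficients in $x_0'$. This follows from Vandermonde's identity and the formula $\binom{x_0}{j}=\frac{x_0}{j}\prod_{0<i<j}\big(\frac{x_0}i-1\big)$. Finally, every chart maps the open unit polydisc into the formal group of $A'$, so (A5) bounds the coefficients of $\theta$ by $\sup\|\theta_0\|_w$. Hence
$$\frac1{mR}\log|\Delta_w|_w\le D_1\xi_w+\frac1m\log\sup\|\theta_0\|_w.\tag{11}$$
The weighted sum of the last terms over all places is $o(1)$.

### 4.4. Archimedean estimates

At an infinite place, use the linear chart of scale $\sqrt T$. Put $\xi_w=0$ in Case I, and $\xi_w=\log(6+\sqrt{gT}\max_i\|\lambda_i\|_w)$ in Case II. For every place $w$, define
$$\beta_w=D_1\xi_w+\epsilon_w\big(60gT+D_0\log(e+eS/F)\big).$$
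We have $|\binom zF|\le(e+e|z|/F)^F$, and $\log R!=o(mR)$. Cauchy's inequalities on the unit polydisc and (A5) therefore give
$$\frac1{mR}\log|\Delta_w|_w\le\beta_w+o(1).\tag{12}$$

### 4.5. The places above $v_0$

Let $w\mid v_0$, and let $u'$ be the image of $u$ in $t_{A'}(\mathbf C_w)$. The chart at $w$ is linear. Write the logarithm $(u',0)$ of $(p',0)$ as $\tilde u+\psi(0,\varepsilon_w)$, with $\tilde u\in W_0$.

In Case I, $\tilde u$ is the orthogonal projection of $u'$ on $V'$. In Case II, $\tilde u=(u',\lambda(u'))$ and $\varepsilon_w=-\lambda(u')$. In both cases the $A'$-component of $\tilde u$ has norm at most $\|u\|$. For the maximum norm,
$$|\varepsilon_w|\le2\,\mathrm d(u,V)\ \ \text{(Case I)},\qquad|\varepsilon_w|\le\max_i\|\lambda_i\|_w\,\mathrm d(u,V)\ \ \text{(Case II)}.\tag{13}$$

**Proposition 4.1.** *If $S|\varepsilon_w|\le\mathfrak e^{-SMN}$, then*
$$\frac1{mR}\log|\Delta_w|_w\le\beta_w-\frac{ST\log\mathfrak e}{72g}+o(1).$$

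*Proof.* Using the frame of (A5) at the origin, write
$$\Phi_f(\zeta,x',y')=f\big(\zeta,\exp(\zeta\tilde u+\psi(x',y'))\big)=\sum_{r,\mathbf j,\mathbf n}c_{r,\mathbf j,\mathbf n}(f)\,\zeta^rx'^{\,\mathbf j}y'^{\,\mathbf n}.$$
The point $sq$ corresponds to $(s,0,s\varepsilon_w)$. Let $\Delta^*$ be the determinant of the Taylor coefficients of weight $<m$ of the $\Phi_f$ at these points. Since $\tilde u\in W_0$, the new local coordinates differ from the chart by a unipotent substitution that respects weights, and by the rescaling of $x_0$. The frame has norm at most $1$ everywhere. Hence $|\Delta_w|_w\le|\Delta^*|_w$.

Let $\mathsf B$ bound all the $\Phi_f$ on the following polydisc:
$$|\zeta|\le2\mathfrak eS,\ |x'|\le1,\ |y'|\le4\quad(w\text{ infinite}),\qquad|\zeta|\le\mathfrak e,\ |x'|<1,\ |y'|<1\quad(w\text{ finite}).$$
On it, $|X_i|\le e^{\xi_w}$ for $i\ge1$. If $w$ is infinite, the argument in $t_{A'}$ has norm at most $2\mathfrak eS\|u\|+4\sqrt{gT}$. If $w$ is finite, it has norm less than $r_{\ell_0}$, and $|P(\zeta)|\le(2\mathfrak e)^{mD_0}$. By (6), we may take
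$$\frac1m\log\mathsf B\le\beta_w+(13S^2+2D_0)\log\mathfrak e+o(1)\le\beta_w+\frac{ST\log\mathfrak e}{72g}+o(1).\tag{14}$$

The row of $\Delta^*$ attached to $s$ and to the exponent $(i,\mathbf j,\mathbf l)$ is
$$\sum_{r\ge i,\ \mathbf n\ge\mathbf l}\binom ri s^{r-i}\binom{\mathbf n}{\mathbf l}(s\varepsilon_w)^{\mathbf n-\mathbf l}\,\big(c_{r,\mathbf j,\mathbf n}(f)\big)_f .$$
By Cauchy's inequalities, the entries of the term of index $(r,\mathbf n)$ are at most
$$\mathsf B\,2^{-\epsilon_w(r+|\mathbf n|)}\,\mathfrak e^{-r-SMN|\mathbf n-\mathbf l|}.$$

Expand $\Delta^*$ by multilinearity. In a nonzero term, different rows use different triples $(r,\mathbf j,\mathbf n)$. Consider the rows for which
$$r<\frac{mST}{6(\nu+1)}\qquad\text{and}\qquad|\mathbf n-\mathbf l|<\frac{mT'}{\nu}.$$
For such a row, $(\mathbf j,\mathbf n)$ has weight less than $m(1+1/\nu)$. By (9), the number of available triples is at most $(e/6+o(1))R$, which is less than $R/2$ for large $m$.

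Each of the other rows contributes a factor at most $\mathfrak e^{-mST/(6(\nu+1))}$, because $MNT'=T$. Since $\nu+1\le3g$, we get
$$|\Delta^*|_w\le R!\;2^{(g+1)R}\,\mathsf B^R\,\mathfrak e^{-mRST/(36g)}.$$
Together with (14), this proves the proposition. ∎

### 4.6. End of the proof

Suppose that the hypothesis of Proposition 4.1 holds at all $w\mid v_0$. These places have total weight at least $1/D$. Combine (10), (11), (12) and the proposition, divide by $T$, and let $m\to\infty$. With $\xi=\sum n_w\xi_w$, we obtain
$$\frac Z{72g}\le\frac Z\gamma+2F+60g+\frac{32g^2S}\delta\log\Big(e+\frac{eS}F\Big)+\eta^*+\frac{8g\xi}M .$$
Since $S/F\le2\gamma D/\log\mathfrak e$, the logarithm is at most $\sqrt\gamma\,\log(e+D/\log\mathfrak e)$. The fourth term is therefore at most $gZ/\gamma$, and the first four have sum at most $5gZ/\gamma$. Consequently
$$Z\le144g\,\big(\eta^*+8g\xi/M\big).\tag{15}$$
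We show that (15) fails for a suitable $\gamma$.

**Case I.** Here $\xi=0$. Apply (1) to $H'$ and to $A'$. At finite places, the norm induced on $V'$ is at most the Néron norm of $H'$. The scalings by $r_\ell$ contribute $O(g\log(e[K_1:\mathbf Q]))=O(g^3h_A)$. Thus
$$\eta\le h_F(H')+\tfrac12\log\frac{\chi(H')}{T^{\dim H'}}+O(g^3h_A),\qquad \eta+\eta'\le h_F(A')+\tfrac12\log\frac{\chi(A')}{T^{g'}}+O(g^3h_A).$$
By (A2), (3), (7) and the definition of $S_0$,
$$\eta^*\ll g^3\frac S{S_0}\big(h_A+\log^+\chi(H)\big),\qquad Z\ge\gamma^2\frac S{S_0}\big(h_A+\log^+\chi(H)\big).$$
So (15) is false when $\gamma$ is a sufficiently large absolute multiple of $g^2$. The hypothesis of Proposition 4.1 must then fail at some $w\mid v_0$, and (13) gives
$$-\log \mathrm d(u,V)\le2SN\log\mathfrak e\le4S_0N_{S_0}(0)\log\mathfrak e .$$
Here $N_{S_0}(0)^t=\delta(8g\gamma S_0)^g/\chi(A)$, with $S_0\ll g^4\mathfrak a$ and $\delta\ll g^4\mathfrak d$. Returning from $L/\alpha$ to $L$ proves Theorem 1.2. ∎

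**Case II.** By (8) and Chebyshev's bound for the number of primes, $\xi\ll M+\log(B\gamma)$. Hence $\xi/M\ll\sigma\log\mathfrak e+\log\gamma$. We have $\eta'=0$, and (1) gives
$$\eta=h_F(A')+\tfrac12\log\frac{\chi(A')}{T^{g'}}+\vartheta,\qquad\vartheta=\sum_{w\text{ finite}}n_w\sum_i\log|\varpi_i|_w^{-1}.$$
The places above $v_0$ and the primes $\ell\le M$ contribute $O(1)$ to $\vartheta$. Thus $\vartheta\le g\log N+O(1)$, and $\eta^*\ll\log(a\gamma)$.

Suppose now that $A$ has complex multiplication. We claim that
$$\vartheta\le\tfrac{t'}2\log N+O(1).\tag{16}$$
The variety $A$ has only finitely many abelian subvarieties up to automorphisms [LOZ]. So $A'/H'$ belongs to a finite set of CM varieties that depends only on $A$.

Let $\mathsf E$ be a CM algebra of degree $2t'$ acting on $A'/H'$, with type $\Psi$. Work over a fixed Galois number field that contains $K_1$ and all conjugates of the factors of $\mathsf E$. For all but finitely many $w$, the invariant differentials of the reduction split into eigenlines indexed by $\Psi$, and the $2t'$ characters of an order of $\mathsf E$ remain distinct modulo $w$.

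The Cartier operator commutes with endomorphisms and is $\ell^{-1}$-linear. It therefore kills the line indexed by $\psi\in\Psi$ unless $\mathrm{Fr}_w^{-1}\psi\in\Psi$. It also commutes with pull-back to $A'$. Hence the integer $\kappa$ of Lemma 3.4(b) is at most $|\Psi\cap\mathrm{Fr}_w\Psi|$.

The type $\Psi$ contains half of each Galois orbit of characters, so this cardinality has mean $t'/2$ over the Galois group. Chebotarev's theorem, in Mertens's form, gives
$$\sum_{M<\ell<MN}\ \sum_{w\mid\ell}n_w\,|\Psi\cap\mathrm{Fr}_w\Psi|\,\log(1/r_\ell)=\tfrac{t'}2\log N+O(1).$$
Since $\sum\ell^{-2}\log\ell$ converges, (16) follows. By (3) and (A2) we then have
$$\eta\le\tfrac12\log\big(\chi(A')N^{t'}/T^{g'}\big)+O(1)\le O(\log\gamma).$$

With or without complex multiplication, the right-hand side of (15) is therefore $O(\sigma\log\mathfrak e+\log\gamma)$. Its left-hand side is at least $\gamma^2\sigma\log\mathfrak e/D$. So (15) is false for a sufficiently large constant $\gamma$, which we now fix. By (8) and (13),
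$$-\log \mathrm d(u,V)\le SMN\log\mathfrak e+O(\log B)\le O(N\log B).$$
Finally, $N\le2N_S(0)\ll\prod_i(\sigma\alpha_i)^{g_i/t}$. This proves Theorem 1.4. ∎

## 5. Proof of Theorem 1.1

### 5.1. Reduction to three types of groups

**Lemma 5.1.** *There is a finite set of nonzero quotients of $G_{\overline{\mathbf Q}}$, each an abelian variety, a torus or a vector group, with the following property. For every $H$, one of these quotients $\pi:G\to G^*$ satisfies $\operatorname{codim}\pi(H)\ge(t/g)\dim G^*$.*

*Proof.* Let $\operatorname{ab}(\cdot)$ denote the dimension of the largest abelian quotient. It is additive in exact sequences. Call $\operatorname{ab}/\dim$ the slope.

Choose a nonzero connected subgroup of maximal slope, of maximal dimension among these, and repeat in the quotient. This gives a filtration $0=G_0\subset\dots\subset G_r=G$, independent of $H$. Its successive quotients have dimensions $g_i$ and slopes $\mu_1>\dots>\mu_r\ge0$. Every nonzero quotient of $G_i/G_{i-1}$ has slope at least $\mu_i$.

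Let $t_i$ be the dimension of $(H+G_i)/(H+G_{i-1})$, which is a quotient of $G_i/G_{i-1}$. Put $s_j=\sum_{i\ge j}(t_i-tg_i/g)$. Then $s_1=0$, and we let $j$ be the largest index with $s_j\ge0$.

If $\mu_j=0$, then $G/G_{j-1}$ is the product of a torus and a vector group. The image of $H$ splits accordingly, and one of the two factors has the required property.

If $\mu_j>0$, let $G^*$ be the largest abelian quotient of $G/G_{j-1}$. It has dimension $\sum_{i\ge j}\mu_ig_i$. The image of $H$ has codimension $\operatorname{ab}(G/(H+G_{j-1}))\ge\sum_{i\ge j}\mu_it_i$. It remains to note that
$$\sum_{i\ge j}\mu_i(t_i-tg_i/g)=\mu_js_j+\sum_{i>j}(\mu_i-\mu_{i-1})s_i\ge0.\qquad∎$$

These quotients are defined over a fixed number field. Passing to one of them preserves (H) and does not increase $g/t$. It multiplies $h$, $\log b$, $\|u\|$ and $\mathrm d(u,V)$ by at most a constant. We may therefore assume that $G$ is of one of the three types.

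If $v_0\mid\ell_0$, we may also multiply $u$ by a fixed power of $\ell_0$, so that $e\|u\|<r_{\ell_0}^2$. At such a place, $sp\in G'$ with $s\ge1$ implies $u\in t_{G'}$. Hence (H) implies the non-torsion hypotheses of Theorem 1.2 and of [G07]. Below, $c$ denotes constants that depend on $k$ only through $D$, except in the last step.

### 5.2. Linear groups

For a vector group, Liouville's inequality gives $\log \mathrm d(u,V)\ge-c(\log b+h)$.

For a torus and archimedean $v_0$, we use [G14, Théorème 2.1]. Its parameter $s$ equals $t$ by (H). For $x\ge\max\{h,\mathfrak e\|u\|\}$ and $y=1+\log(e+x)/\log\mathfrak e$, it gives
$$\log \mathrm d(u,V)\ge-c\,y^{1/t}(\log b+y\log\mathfrak e)(1+x/\log\mathfrak e)^{g/t}.$$
Taking $\mathfrak e=eh$ yields (2).

For a torus and ultrametric $v_0$, we use the semi-abelian case of [G07, Théorème 1.3]. With $y=\lceil D\log b\rceil$, it gives
$$\log \mathrm d(u,V)\ge-c\,y\Big(1+y^{-1}\max_{s\le cy}h(sp)\Big)^{g/t}.$$
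Since $h(sp)\le csh$, this is again (2).

### 5.3. Abelian varieties

Fix an integral polarization $L_0$. We have $\log\chi_{L_0}(H)\le c\log b$ by [G06, Lemme 4.8]. The vector $d\varphi_H(u)$ is a nonzero logarithm of a point of height at most $c\chi_{L_0}(H)^2h$. Liouville's inequality therefore gives
$$\log \mathrm d(u,V)\ge-c\,\chi_{L_0}(H)^2h .$$
This proves (2) if $H=0$, and also if $H\ne0$ and $\chi_{L_0}(H)^2\le h^{1/t}$. We may thus assume that $\log h\le c\log b$.

Apply Theorem 1.4 with $n=1$ and $\alpha_1=ch$. Take $\mathfrak e=e\sqrt h$ if $v_0$ is archimedean, and $\mathfrak e=e$ otherwise. We get
$$\log \mathrm d(u,V)\ge-c(\log b)(\sigma h)^{g/t}.$$
Here $\sigma\le c$ if $v_0$ is archimedean or $A$ has complex multiplication, which proves (2) in these cases.

In the remaining case $\sigma\le c\log(eh)$. Theorem 1.2, with $\alpha=\lceil ch\rceil$, gives the same inequality with $\log b$ in place of $\sigma$. This proves the last assertion of Theorem 1.1.

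It remains to prove (2) for ultrametric $v_0$, with constants that may now depend on $k$. By the Mordell–Weil theorem, the vectors $z$ with $\|z\|<r_{\ell_0}$ and $\exp z\in A(k)$ form a free group of finite rank. Fix a basis $z_1,\dots,z_r$. Then $u=\sum m_jz_j$ with $|m_j|\le c\sqrt h$.

Let $A_*\subset A^r$ be the smallest abelian subvariety whose Lie algebra contains $\mathbf z=(z_1,\dots,z_r)$. Let $H_*$ be the identity component of $\{x\in A_*:\sum m_jx_j\in H\}$. It is proper because $u\notin V$, and $h(t_{H_*})\le c\log(bh)$. By the minimality of $A_*$, the vector $\mathbf z$ satisfies (H) with respect to $H_*$.

Theorem 1.4, applied to the fixed variety $A_*$ and a fixed multiple of $\mathbf z$, gives $\log \mathrm d(\mathbf z,t_{H_*})\ge-c\log(bh)$. Cramer's rule and Liouville's inequality give $\mathrm d(\mathbf z,t_{H_*})\le(bh)^c\,\mathrm d(u,V)$. Hence $\log \mathrm d(u,V)\ge-c\log(bh)$, which implies (2). ∎

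## References

[AG] M. Ably, É. Gaudron, Approximation diophantienne sur les courbes elliptiques à multiplication complexe, *C. R. Acad. Sci. Paris* 337 (2003).

[Bak] A. Baker, A sharpening of the bounds for linear forms in logarithms II, *Acta Arith.* 24 (1973).

[Bal] F. Ballaÿ, Mesures d'indépendance linéaire de logarithmes dans un groupe algébrique commutatif dans le cas rationnel, *Dissertationes Math.* 543 (2019).

[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[Bo96] J.-B. Bost, Périodes et isogénies des variétés abéliennes sur les corps de nombres, *Astérisque* 237 (1996).

[Bo01] J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, *Publ. Math. IHÉS* 93 (2001).

[Ch] G. V. Chudnovsky, Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent, arXiv:2611.30820.

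[Da] S. David, Minorations de formes linéaires de logarithmes elliptiques, *Mém. Soc. Math. France* 62 (1995).

[DH] S. David, N. Hirata-Kohno, Linear forms in elliptic logarithms, *J. reine angew. Math.* 628 (2009).

[FN] S. Fischler, M. Nakamaye, Seshadri constants and interpolation on commutative algebraic groups, *Ann. Inst. Fourier* 64 (2014).

[G05] É. Gaudron, Mesures d'indépendance linéaire de logarithmes dans un groupe algébrique commutatif, *Invent. Math.* 162 (2005).

[G06] É. Gaudron, Formes linéaires de logarithmes effectives sur les variétés abéliennes, *Ann. Sci. École Norm. Sup.* 39 (2006).

[G07] É. Gaudron, Étude du cas rationnel de la théorie des formes linéaires de logarithmes, *J. Number Theory* 127 (2007); arXiv:math/0410082.

[G14] É. Gaudron, Minorations simultanées de formes linéaires de logarithmes de nombres algébriques, *Bull. Soc. Math. France* 142 (2014); arXiv:1004.3652.

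[GR] É. Gaudron, G. Rémond, Théorème des périodes et degrés minimaux d'isogénies, *Comment. Math. Helv.* 89 (2014).

[He] M. Herblot, Algebraic points on meromorphic curves, preprint, 2012.

[HK] N. Hirata-Kohno, Formes linéaires de logarithmes de points algébriques sur les groupes algébriques, *Invent. Math.* 104 (1991).

[Lau] M. Laurent, Linear forms in two logarithms and interpolation determinants, *Acta Arith.* 66 (1994).

[Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LOZ] H. W. Lenstra, F. Oort, Yu. G. Zarhin, Abelian subvarieties, *J. Algebra* 180 (1996).

[OAI] OpenAI, The irrationality exponent of π is 2, preprint, September 2026, github.com/openai/math.

[Ré] G. Rémond, Propriétés de la hauteur de Faltings, *Ann. Sc. Norm. Super. Pisa* 23 (2022).

[Si] A. Silverberg, Fields of definition for homomorphisms of abelian varieties, *J. Pure Appl. Algebra* 77 (1992).
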